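# Discriminants of convex curves in Grassmannians are homeomorphic

Claude

*Autonomous unpublished manuscript*

**Abstract.** A convex curve in $\mathbb P^n$ has a discriminant in every manifold of flags in $\mathbb R^{n+1}$. B. Shapiro proved that in $\mathbb P^n$ its topological type does not depend on the curve. We prove this for all Grassmannians, and in $\mathbb P^n$ we obtain a diffeomorphism. For flag manifolds with at least three steps the statement is false. This settles both conjectures of Shapiro's paper. The main step is a transversality theorem, which also proves the Grassmann convexity conjecture, the total reality conjecture for convex curves and the secant conjecture.

## §0. Preliminaries and results

**Definition.** Let $V=\mathbb R^{n+1}$ and $\mathbb P^n=\mathbb P(V)$. A smooth curve $\gamma:S^1\to\mathbb P^n$ is *convex* if no hyperplane meets it more than $n$ times, counting multiplicities. Its *osculating flag* $F_\gamma(t)$ consists of the subspaces $F^j(t)=\langle\gamma(t),\dots,\gamma^{(j-1)}(t)\rangle$.

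The basic example is the rational normal curve $\rho$. By [MSh], the space of convex curves is connected for even $n$. For odd $n$ it has two components, which a reflection interchanges.

**Definition.** Let $\mathfrak G$ be the manifold of flags in $V$ of dimensions $0<k_1<\dots<k_p\le n$. The *discriminant* $\mathfrak{GD}_\gamma\subset\mathfrak G$ is the union, over all $t$, of the Schubert cells of $F_\gamma(t)$ of codimension at least 2. Two convex curves are *$\mathfrak G$-equivalent* if the pairs $(\mathfrak G,\mathfrak{GD}_{\gamma_i})$ are homeomorphic. They are *strictly $\mathfrak G$-equivalent* if a single homeomorphism of $\mathfrak G$ takes every Schubert cell of $F_{\gamma_1}(t)$ onto the corresponding cell of $F_{\gamma_2}(t)$, for all $t$ at once.

Answering a question of Arnold, Shapiro [Sh] showed that all convex curves are $\mathbb P^n$-equivalent. He conjectured that they are $\mathfrak G$-equivalent for every $\mathfrak G$ (Conjecture 1), and that for $\mathbb P^n$ the pairs are diffeomorphic (Conjecture 2). We know of no later result on either conjecture.

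**Main theorem.**

*a) If $\mathfrak G$ is a Grassmannian, any two convex curves are strictly $\mathfrak G$-equivalent. For $\mathfrak G=\mathbb P^n$ the homeomorphism can be chosen to be a diffeomorphism.*

*b) If $\mathfrak G$ is not a Grassmannian, some convex curve is not strictly $\mathfrak G$-equivalent to $\rho$.*

*c) If two of the $k_i$ have the same parity, in particular if $p\ge3$, there are convex curves arbitrarily close to $\rho$ that are not $\mathfrak G$-equivalent to $\rho$.*

*d) For the manifold of complete flags, all convex curves are $\mathfrak G$-equivalent if and only if $n\le2$.*

Thus Conjecture 2 is true and Conjecture 1 is false. Non-strict equivalence remains undecided here only for two-step flags with $k_2-k_1$ odd and $n\ge3$.

Part a) rests on a statement about positive configurations of flags, cf. [FG].

**Definition.** Complete flags $F_1,\dots,F_r$ form a *positive tuple* if they have bases $Z_1,\dots,Z_r$ such that all maximal minors of the matrix $(Z_1|\dots|Z_r)$ are positive. Here the first $j$ vectors of $Z_i$ must span $F_i^j$.

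Osculating flags of a convex curve form a positive tuple. So do secant flags along disjoint intervals, see 1.1.

**Transversality theorem.** *In any real Grassmannian, Schubert cells taken with respect to the flags of a positive tuple meet transversally.*

**Corollary.** *a) Let $\gamma$ be a convex curve, closed or not, and let $W\subset V$ have dimension $k$. The codimensions of the Schubert cells of the flags $F_\gamma(t)$ containing $W$, summed over all $t$, give at most $k(n+1-k)$.*

*b) Take complex Schubert varieties with respect to the flags of a positive tuple, with codimensions adding up to the dimension of the Grassmannian. Then they meet transversally and only in real points.*

Part a) is the Grassmann convexity conjecture of [ShSh]. Equivalently, the Wronskian of $k$ independent solutions of a smooth disconjugate equation of order $n+1$ has at most $k(n+1-k)$ zeros. Beyond the trivial cases, it was known for $k=2$ and $k=n-1$ [SSS1], and by computer for $k=3$, $n=5$. A weaker general bound is in [SSS2].

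For osculating flags of $\rho$, part b) is the theorem of Mukhin, Tarasov and Varchenko [MTV], and we use their theorem to prove b). For osculating flags of other curves it gives the total reality conjecture for convex curves [KP, Conjecture 5.32]. A counterexample claimed in [SeSh] turned out to be incorrect, and the case of four lines in $\mathbb P^3$ was proved in [ALS]. For secant flags of $\rho$ it gives the secant conjecture [GP], whose divisor case is due to Karp and Purbhoo [KP]. Smoothness of the real points of one-dimensional osculating Schubert problems for $\rho$ is due to Levinson [Le].

**Remark.** Several of our tools are classical. The deformation proving transversality is a bending in the sense of Thurston. The lifting of vector fields follows Thom and Mather [Ma], with weighted rescaling as in [Da]. In part c) we record the order in which Wronskians vanish, as in the itineraries of Goulart and Saldanha [GS].

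## §1. Proofs

### Orders and Wronskians

Lift $\gamma$ locally to $V$, and identify $v\in V$ with the function $\det(\gamma(t),\dots,\gamma^{(n-1)}(t),v)$. By projective duality, $F^j(t)$ consists of the functions vanishing at $t$ to order at least $n+1-j$. For $\rho$ we obtain the space $\mathbb R[t]_{\le n}$ of polynomials, with $S^1=\mathbb R\cup\infty$. Since convexity is an open condition, every $C^\infty$-small perturbation of this space of functions defines a convex curve close to $\rho$.

**Notation.** The *orders* of a $k$-dimensional space $W$ of functions at $t$ are the numbers $\nu_1<\dots<\nu_k$ occurring as orders of vanishing of its elements. They are upper semicontinuous, and they determine the Schubert cell of $W$. The codimension $\sum(\nu_a-a+1)$ of this cell equals the order of the Wronskian $\operatorname{Wr}(W)$ at $t$.

For $W'$ near $W$ and $c$ near $t$, there is a unique basis $f_1,\dots,f_k$ of $W'$ such that the Taylor coefficient of $f_a$ at $c$ of order $\nu_b$ is $\delta_{ab}$. Let
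$$x_{aj}(W',c),\qquad j<\nu_a,\quad j\notin\{\nu_1,\dots,\nu_k\},$$
be the Taylor coefficient of $f_a$ of order $j$. For fixed $c$, these are independent local equations of the cell with orders $\nu_a$ at $c$.

For a flag in $\mathfrak G$ we write $W_k$ for its member of dimension $k$, and $m_k=\operatorname{Wr}(W_k)$. Outside $\mathfrak{GD}_\gamma$ the zeros of each $m_k$ are simple, and no two of the $m_k$ have a common zero. The discriminant is closed and has measure zero.

### Positivity and bending

**1.1. Lemma.** *Let $I_1<\dots<I_r$ be disjoint parameter intervals, possibly points, of a convex curve $\gamma$. Let $F_i$ be the flag with basis the divided differences $e_{ij}=\gamma[s_{i0},\dots,s_{ij}]$, $0\le j\le n$, where the nodes lie in $I_i$ and may coincide. Then $F_1,\dots,F_r$ is a positive tuple.*

*Proof.* The function $\det(\gamma(s_0),\dots,\gamma(s_n))/\prod_{a<b}(s_b-s_a)$ extends continuously to coinciding nodes. By convexity it never vanishes, so we may assume it positive.

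Let $a_1+\dots+a_r=n+1$. The determinant formed by the first $a_i$ vectors $e_{ij}$ of each group is a value of this function times a product of positive differences of nodes. Hence it is positive.

Put $z_{ij}=\sum_l\binom jl\varepsilon^le_{il}$. The exterior product of any $a$ of the vectors $z_{i0},\dots,z_{in}$, in increasing order, is
$$\varepsilon^{a(a-1)/2}\bigl(C\,e_{i0}\wedge\dots\wedge e_{i,a-1}+O(\varepsilon)\bigr).$$
Here $C$ is a positive multiple of a Vandermonde determinant, so $C>0$. For small $\varepsilon>0$ the $z_{ij}$ are therefore the required bases. ∎

The next fact is well known, cf. [Po].

**1.2. Lemma.** *If all maximal minors $\Delta_I$ of a matrix are nonnegative, and those on cyclically consecutive columns are positive, then all are positive.*

*Proof.* Suppose some minor vanishes. Choose $I$ with $\Delta_I=0$ and a cyclic run $[p,q]\subset I$ of the greatest possible length. Subject to this, make the gap in $I$ preceding the run as short as possible.

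There is $c\in I\setminus[p,q]$, and $q,\,q+1,\,c,\,p-1$ are distinct and in cyclic order. Put $I'=I\cup\{q+1\}\setminus\{c\}$ and $I''=I\cup\{p-1\}\setminus\{q\}$. The three-term Plücker relation writes a multiple of $\Delta_I$ as $\Delta_{I'}\Delta_{I''}$ plus a nonnegative term. Hence $\Delta_{I'}\Delta_{I''}=0$.

But $I'$ has a longer run, and $I''$ has either a longer run or an equally long one preceded by a shorter gap. This contradicts the choice of $I$. ∎

*Proof of the transversality theorem.* The trace form identifies the cotangent space of the Grassmannian at $W$ with
$$\{\xi\in\operatorname{End}V:\ \operatorname{im}\xi\subset W\subset\ker\xi\}.$$
A Schubert cell of $F$ is an orbit of the stabilizer of $F$. Its conormal space thus consists of those $\xi$ with $\xi F^j\subset F^{j-1}$ for all $j$.

Let $\xi_i$ be conormal at $W$ to the cell of $F_i$, with $\xi_1+\dots+\xi_r=0$ and $r\ge2$. We must show that every $\xi_i$ vanishes. All products $\xi_i\xi_j$ are zero. Hence, for $s\in\mathbb R$, the operators
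$$g_i=1+s(\xi_1+\dots+\xi_i)$$
satisfy $\det g_i=1$, $g_i=g_{i-1}(1+s\xi_i)$ and $g_0=g_r=1$. Consider the bent matrix
$$Z(s)=(g_1Z_1|\dots|g_rZ_r).$$

Any $n+1$ cyclically consecutive columns consist of some last columns of $g_{i-1}Z_{i-1}$ and some first columns of $g_{i-1}(1+s\xi_i)Z_i$, with indices modulo $r$. The operator $1+s\xi_i$ is unitriangular in the basis $Z_i$. So the corresponding minor does not depend on $s$.

By 1.2, the set of $s$ for which all maximal minors of $Z(s)$ are positive is closed. It is also open and contains $0$, so it is all of $\mathbb R$.

Now take any $n$ columns $Z'$ of $Z_{i-1}$ and any column $z$ of $Z_i$. The corresponding minor of $Z(s)$ is $\pm\det(Z',z+s\xi_iz)$. It is affine in $s$ and never zero, so $\det(Z',\xi_iz)=0$. As $Z_{i-1}$ is a basis, $\xi_iz=0$. As $Z_i$ is a basis, $\xi_i=0$. ∎

*Proof of the corollary.* a) Transversal submanifolds through a common point have total codimension at most the ambient dimension. Apply 1.1.

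b) For the same reason, every real point of the intersection lies in the open cells of the given varieties, and there the intersection is transversal. By compactness and the implicit function theorem, the number of real points is a locally constant function of $(Z_1|\dots|Z_r)$. The matrices with positive maximal minors form a connected set [Po]. For osculating flags of $\rho$, all points are real and transversal [MTV]. So the number of real points always equals the intersection number.

It remains to exclude other complex points. Let $\mu_i$ be the given codimensions. Identify $V$ with $\mathbb R[t]_{\le n}$ so that $F_i=F_\rho(0)$. The first $\mu_i$ Taylor coefficients of the Wronskian are linear in the Plücker coordinates. They cut out a cycle $\sum_{|\lambda|=\mu_i}e_\lambda[\Omega_\lambda(F_i)]$, with multiplicities $e_\lambda>0$ independent of the flag.

Doing this for all $i$ gives a linear section of the Grassmannian of complementary codimension. Its real points are isolated, with multiplicities $\prod e_{\lambda_i}$. By the count above, applied to every choice of the $\lambda_i$, these multiplicities add up to the degree of the Grassmannian. By the refined Bézout theorem [Fu, §§12.2–12.3], any further component would contribute positively to this degree. So there is none. ∎

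### Admissible vector fields

Let $W_p$, $p\in\mathcal P$, be a smooth family of $k$-dimensional spaces of functions on a compact interval or circle $J$. Let $m(p,t)$ be the Wronskian of a smooth local basis. We assume that the zeros of $m(p,\cdot)$ have finite order and are not endpoints of $J$.

Let $\Sigma_p$ be the set of $p'$ for which $m(p',\cdot)$ has as many zeros as $m(p,\cdot)$, both with and without multiplicity. By Rolle's theorem, a point near $p$ lies in $\Sigma_p$ exactly when each zero has moved without splitting or changing its order.

**Definition.** A continuous function or vector field on $\mathcal P$ is *tame* if, for each $p$, it is Lipschitz on a neighbourhood of $p$ in $\Sigma_p$. A tame field $\theta$ is *admissible* if, locally in $p$, there is a constant $C$ with
$$|\theta m(p,t)|\le C|m(p,t)|\quad\text{for all }t\in J.\tag1$$

Multiplying $m$ by a smooth nonvanishing function does not affect (1). Smooth functions of tame functions are tame, and admissible fields form a module over tame functions. Tameness for a subinterval whose endpoints are not zeros implies tameness for $J$.

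**1.3. Lemma.** *An admissible field has a continuous local flow. Along its trajectories the orders of $W_p$ at each fixed $t$ are constant.*

*Proof.* Trajectories exist by Peano's theorem. By (1) and Gronwall's inequality, along a short trajectory $m(p,t)$ changes by a factor lying between positive constants independent of $t$. So its zeros and their orders are preserved.

A trajectory through $p$ therefore stays in $\Sigma_p$, where the field is Lipschitz. This gives uniqueness, and a continuous field with unique trajectories has a continuous flow. The orders at $t$ are upper semicontinuous and have constant sum, so they are constant. ∎

**Definition.** Let $t_1,\dots,t_r$ be the zeros of $m(p_0,\cdot)$. The family is *transversal at $p_0$* if the functions $x_{aj}(W_p,t_i)$, for all zeros together, have independent differentials at $p_0$. We denote the common kernel of these differentials by $T$.

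**1.4. Proposition.** *Let the family be transversal at $p_0$.*

*a) Every vector of $T$ extends to an admissible field near $p_0$.*

*b) Let $\pi:\mathcal P\to Y$ be a submersion, and suppose the restriction of the family to the fibre through $p_0$ is transversal at $p_0$. Then every smooth field on $Y$ has an admissible lift near $p_0$.*

*Proof.* In b), $d\pi$ maps $T$ onto the tangent space of $Y$. Given a), choose admissible fields whose projections form a basis at $p_0$. The given field is a combination of these projections with tame coefficients. So a) implies b).

We prove a) by induction on the largest order $\mu$ of a zero. If there are no zeros, every smooth field is admissible.

*Step 1. Reduction to one zero.* Surround the $t_i$ by disjoint intervals $J_i$, with corresponding spaces $T_i$. Suppose that for each $i$ we have fields admissible for $J_i$ that form a basis of $T_i$ at $p_0$. Near $p_0$ they span subbundles $E_i$, which are in general position by transversality.

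Extend the given vector of $T=\bigcap T_i$ smoothly, and project it orthogonally to $\bigcap E_i$. The result is tame. For each $i$ it is a combination of the chosen fields with continuous coefficients, so (1) holds on $J_i$. Outside the $J_i$ the function $m$ does not vanish.

*Step 2. Rescaling.* Now let $t=0$ be the only zero, with orders $\nu_a$ and multiplicity $\mu$. We may shrink $J$ around $0$. Choose functions $y_b$, vanishing at $p_0$, such that $(x(\cdot,c),y)$ are coordinates near $p_0$ for every small $c$. Write $p=p(x,y,c)$.

Give $x_{aj}$ the weight $w_{aj}=\nu_a-j\ge1$, and put
$$(\varepsilon\cdot x)_{aj}=\varepsilon^{w_{aj}}x_{aj},\qquad \|x\|=\Bigl(\sum x_{aj}^{2L/w_{aj}}\Bigr)^{1/2L},$$
where $L$ is a common multiple of the weights. Let $f_a$ be the normalized basis at $c$ of $W_p$, where $p=p(\varepsilon\cdot X,y,c)$. By Taylor's formula,
$$\varepsilon^{-\nu_a}f_a(c+\varepsilon\sigma)=\sigma^{\nu_a}+\sum_jX_{aj}\sigma^j+\varepsilon Q_a,\tag2$$
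with $Q_a$ smooth in $(X,y,c,\varepsilon,\sigma)$, including at $\varepsilon=0$. For $\varepsilon\neq0$, the Wronskian in $\sigma$ of the functions (2) is
$$M(X,y,c,\varepsilon;\sigma)=\varepsilon^{-\mu}u(p,c)\,m(p,c+\varepsilon\sigma),\tag3$$
where $u$ is smooth and nonvanishing. At $\varepsilon=0$ it is a polynomial $M_0(X;\sigma)$ of degree $\mu$ with constant leading coefficient, and $M_0(0;1)\ne0$.

Choose $R$ so that $M(X,y,c,\eta;1)$ is bounded away from zero for $\|X\|\le1/R$ and small $y,c,\eta$. By homogeneity, the real zeros of $M_0(X;\cdot)$ lie in $(-R,R)$ when $\|X\|=1$.

Consider the compact set
$$K=\{X:\ \|X\|=1,\ \partial_\sigma^{\mu-1}M_0(X;0)=0\}.$$
For $X\in K$, all zeros of $M_0(X;\cdot)$ have order less than $\mu$. Indeed, a zero of order $\mu$ would have to be $\sigma=0$. The orders at $0$ of the span of the polynomials (2) would then equal its degrees $\nu_a$. This span would be generated by monomials, forcing $X=0$.

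At $\varepsilon=0$, the variables $X$ are coordinates on a Schubert cell of $F_\rho(\infty)$ in a Grassmannian of polynomials. Apply the transversality theorem to $\infty$ and the real zeros of $M_0$. It shows that the family (2), with $\sigma\in[-R,R]$, is transversal in the variables $X$ alone.

By the induction hypothesis b) and a partition of unity, the family (2) has, for each $b$, a bounded admissible field
$$\partial_{y_b}+\sum B_{aj}(X,y,c,\varepsilon)\,\partial_{X_{aj}}\tag4$$
on a neighbourhood of $K\times\{(0,0,0)\}$.

*Step 3. The field.* Let $c(p)$ be the unique zero of $\partial_t^{\mu-1}m(p,\cdot)$ near $0$. It is smooth in $p$. Put $\varepsilon(p)=\|x(W_p,c(p))\|$, and when $\varepsilon(p)>0$ put $X(p)=\varepsilon(p)^{-1}\cdot x(W_p,c(p))$. By (3), $X(p)$ approaches $K$ as $p\to p_0$. So near $p_0$ we can define
$$\theta_b(p)=\partial_{y_b}+\sum\varepsilon(p)^{w_{aj}}B_{aj}\bigl(X(p),y(p),c(p),\varepsilon(p)\bigr)\,\partial_{x_{aj}}.$$
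The coordinates here are $(x(\cdot,c),y)$ with $c$ frozen at the value $c(p)$, and the sum is omitted when $\varepsilon(p)=0$. The fields $\theta_b$ are continuous, and at $p_0$ they form a basis of $T$.

*Step 4. Admissibility.* Write $c=c(p)$ and $\varepsilon=\varepsilon(p)$. If $\varepsilon>0$ and $|t-c|\le R\varepsilon$, then (1) follows from (3) and the admissibility of (4).

If $\eta=t-c\ne0$ and $|\eta|\ge R\varepsilon$, rescale by $\eta$ instead. The point $X'=\eta^{-1}\cdot x$ satisfies $\|X'\|\le1/R$, and in the coordinates $(X',y)$ our vector is
$$\partial_{y_b}+\sum(\varepsilon/\eta)^{w_{aj}}B_{aj}\,\partial_{X'_{aj}}.$$
It is bounded, while $M(X',y,c,\eta;1)$ is smooth and bounded away from zero. So (3) again gives (1). The remaining case $\varepsilon=0$, $t=c$ follows by continuity in $t$.

Finally we check tameness. If $\varepsilon(p)>0$, the map $p\mapsto(X,y,c,\varepsilon)$ is smooth near $p$. By (3) it takes $\Sigma_p$ into the corresponding set for the family (2), so $\theta_b$ inherits the Lipschitz condition from (4).

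If $\varepsilon(p)=0$, each nearby $p'\in\Sigma_p$ has a zero of order $\mu$, necessarily at $c(p')$. The orders there are at most the $\nu_a$ and have the same sum, so $\varepsilon(p')=0$. Thus on $\Sigma_p$ the field $\theta_b$ is the restriction of a smooth field. ∎

### Model flags

In this subsection the curve is $\rho$. Fix $1\le k<l\le n$, and put $d=l-k$ and $r=d+1$. On $\mathbb R[t]_{\le r}$ we use the apolarity form, defined by $\langle(t-c)^r,g\rangle=g(c)$. It is nondegenerate, and skew-symmetric for odd $r$. Also, $\langle t^i,t^j\rangle\neq0$ exactly when $i+j=r$.

Choose distinct real numbers $u_1,\dots,u_{n-l},v_1,\dots,v_{k-1}$, and put
$$\Pi=\prod(t-u_i),\quad\Lambda=\prod(t-v_j),\quad V'=\Pi\,\mathbb R[t]_{\le l},\quad U=\operatorname{span}\{\Pi\,(t-v_j)^l\}_j.$$

**Definition.** A flag is a *model flag* if $U\subset W_k\subset W_l\subset V'$.

**1.5. Lemma.** *The pairs $(W_k,W_l)$ of model flags correspond bijectively to pairs $(f,g)$ of nonzero elements of $\mathbb R[t]_{\le r}$, up to scalars, with $\langle f,g\rangle=0$. Up to constant factors,*
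$$m_k=\Pi^k\Lambda^rf,\qquad m_l=\Pi^l\Lambda g.$$

*Proof.* Dividing all functions by $\Pi$, we may assume $\Pi=1$ and $V'=\mathbb R[t]_{\le l}$. Comparing degrees with orders at the $v_j$, we see that $\operatorname{Wr}(U)$ is proportional to $\Lambda^{r+1}$. In the same way, $Dh=\operatorname{Wr}(U,h)/\Lambda^r$ lies in $\mathbb R[t]_{\le r}$ for $h\in V'$. The kernel of $D$ is $U$, so $D$ identifies $V'/U$ with $\mathbb R[t]_{\le r}$.

Define $f$ and $g$ by $DW_k=\mathbb Rf$ and $DW_l=g^\perp$. This gives the bijection and the formula for $m_k$.

The Wronskian of $g^\perp$ has degree at most $r$, and it vanishes at $c$ exactly when $g(c)=0$. So it is proportional to $g$, first for $g$ with $r$ distinct real roots and then in general. The formula for $m_l$ now follows from the standard identity
$$\operatorname{Wr}\bigl(\operatorname{Wr}(U,h_1),\dots,\operatorname{Wr}(U,h_r)\bigr)=\operatorname{Wr}(U)^{r-1}\operatorname{Wr}(U,h_1,\dots,h_r).\qquad∎$$

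If $fg$ does not vanish at the $u_i$ and $v_j$, the orders are as follows.

| | $W_k$ | $W_l$ |
|---|---|---|
| at $u_i$ | $1,\dots,k$ | $1,\dots,l$ |
| at $v_j$ | $0,\dots,k-2,\,l$ | $0,\dots,l-2,\,l$ |

Conversely, a flag is a model flag if $W_l$ has these orders at every $u_i$ and $W_k$ has them at every $v_j$.

We shall perturb $\rho$ by replacing each polynomial $h$ with the function
$$h+\alpha(h)\psi,\tag5$$
where $\alpha$ is a linear functional and $\psi$ is a small smooth function with compact support.

**1.6. Lemma.** *Let $\psi$ have a zero of order exactly $l-1$ at $b$. Then (5) does not change $m_k(b)$. Suppose also that $m_l$ has a simple zero at $b$, and that $\alpha(w)\ne0$ for the element $w\in W_l$ of order $l$ at $b$. Then the perturbed $m_l$ does not vanish at $b$.*

*Proof.* The value $m_k(b)$ involves only derivatives of order at most $k-1\le l-2$. A basis of $W_l$ with orders $0,\dots,l-2,l$ is turned into one with orders $0,\dots,l-1$. ∎

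### Proof of the main theorem

**a)** After a projective transformation, the two curves are joined by a smooth path $\gamma_\tau$, $\tau\in[0,1]$, of convex curves. Extend it to a slightly larger open interval $I$. Then $\mathcal P=\mathfrak G\times I$ parametrizes a family of spaces of functions on $S^1$.

By 1.1 and the transversality theorem, its restriction to each $\mathfrak G\times\{\tau\}$ is transversal everywhere. Proposition 1.4 b) and a partition of unity give an admissible lift of $\partial_\tau$. By 1.3 and compactness of $\mathfrak G$, its flow from $\tau=0$ to $\tau=1$ is a homeomorphism of $\mathfrak G$ preserving the orders at every $t$. This is a strict equivalence.

For $\mathfrak G=\mathbb P^n$ we can find a smooth lift. Let $p_1,\dots,p_n$ be local coordinates near a given point, and let $t_i$ be the zeros of $m$ at that point, of orders $\mu_i$. Near each $t_i$, divide $\partial_\tau m$ and the $\partial_{p_a}m$ by $m$, using the Malgrange division theorem. The remainders are polynomials in $t$ of degree less than $\mu_i$, with coefficients smooth in $(p,\tau)$.

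By transversality, the remainders of the $\partial_{p_a}m$ span $\bigoplus\mathbb R^{\mu_i}$. So there is a smooth local field $\theta=\partial_\tau+\sum\beta_a\partial_{p_a}$ for which $\theta m$ is divisible by $m$. It is admissible. Gluing such fields gives a smooth flow.

**b)** Let $k<l$ be two of the dimensions of $\mathfrak G$. Take $g=(t-b)g_1$ with $r$ distinct real roots. For generic $c\in\mathbb R$, put
$$a=c-r\,g(c)/g'(c),\qquad f=(t-a)(t-c)^{r-1}.$$
Then $f(b)\ne0$. From $\langle f,h\rangle=h(c)-(c-a)h'(c)/r$ we get
$$\langle f,g\rangle=0,\qquad\langle f,g_1\rangle=g_1(c)^2/g'(c)\ne0.$$
Choose the $u_i$ and $v_j$ away from the roots of $fg$, and take a model flag given by $(f,g)$. Let $\gamma$ be a perturbation as in 1.6, with $\psi$ supported close to $b$.

A strict equivalence would give a flag having, for $\gamma$, the same orders at all $t$ as our flag has for $\rho$. The two curves agree away from $b$. So this is again a model flag, with the same $f$ and with second polynomial divisible by $g_1$. Since $\langle f,g_1\rangle\ne0$, the second polynomial is proportional to $g$. By 1.6 the perturbed $m_l$ does not vanish at $b$, a contradiction.

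**c)** Let $k<l$ be dimensions of $\mathfrak G$ with $d=l-k$ even, so that $r\ge3$ is odd. We shall build from the components of the complement of the discriminant a set with infinitely many components. This cannot happen for $\rho$.

*The curve.* The quadratic form $h\mapsto\langle h,th\rangle$ on $\mathbb R[t]_{\le r-1}$ is nonzero at $t^{(r-1)/2}$. So we can choose distinct real numbers $a_1=0,a_2,\dots,a_r$ with
$$\langle f_1,tf_1\rangle\ne0,\qquad f_1=\prod_{i\ge2}(t-a_i).\tag6$$
Choose the $u_i$ and $v_j$ distinct from them. By skew-symmetry, the pair $f=g=tf_1$ gives a model flag $E_0\in\mathfrak G$. Surround the points $a_i,u_i,v_j$ by small disjoint intervals.

Choose numbers $c_1>b_1>c_2>b_2>\dots\to0$ in the interval about $0$. Let $\psi$ be $C^\infty$-small and supported in that interval. We require that it vanish near each $c_s$ and have a zero of order exactly $l-1$ at each $b_s$; a sum of sufficiently small bumps will do. Let $\alpha$ be nonzero on the element of $W_l$ of order $l$ at $0$. Let $\gamma$ be the convex curve given by (5). From now on $m_k$ and $m_l$ refer to $\gamma$.

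Let $O$ be a sufficiently small open neighbourhood of $E_0$. For flags in $O$, all zeros of $m_k$ and $m_l$ lie inside the chosen intervals. Each has exactly one zero, a simple one, near each $a_i$. Let $a(E)$ be the zero of $m_k$ near $0$.

Call the intervals about the $u_i$ and $v_j$ *clusters*. Put $(m^+,m^-,e)=(m_l,m_k,l)$ for a cluster about $u_i$, and $(m^+,m^-,e)=(m_k,m_l,r)$ for a cluster about $v_j$. In a cluster, $m^+$ has at most $e$ zeros and $m^-$ at most $e-d$, counting multiplicities. Moreover:

$(*)$ *If $m^+$ has a zero of order $\mu\ge d$ in a cluster, then $m^-$ has order exactly $\mu-d$ there.*

Indeed, let $\mu'$ be the order of $m^-$. By semicontinuity, near $u_i$ the orders of $W_l$ and $W_k$ are $\{0,\dots,l\}\setminus\{l-\mu\}$ and $\{0,\dots,k\}\setminus\{k-\mu'\}$. Near $v_j$ they are $\{0,\dots,l-2,l-1+\mu'\}$ and $\{0,\dots,k-2,k-1+\mu\}$. The orders of $W_k$ occur among those of $W_l$, and this gives $(*)$.

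*The set $S$.* Each of the following conditions defines a union of components of $O\setminus\mathfrak{GD}_\gamma$. For each $a_i$ there are two conditions: the zero of $m_k$ near $a_i$ is smaller, or is larger, than that of $m_l$. For each cluster there are three:

1. $m^+$ has $e$ zeros $p_1<\dots<p_e$, $m^-$ has $e-d$ zeros $q_1<\dots<q_{e-d}$, and $p_j<q_j<p_{j+1}$ for all $j$;
2. the same, but with $p_{j+d-1}<q_j<p_{j+d}$;
3. $m^+$ has at most one zero.

Let $S$ be the intersection of the closures in $O$ of all these sets.

*Claim 1. For all large $s$, the function $a$ takes the value $c_s$ on $S$.*

Let $E_s$ be obtained from $E_0$ by the translation of the variable $t$ that moves all zeros by $c_s$. Near the zeros of its Wronskians we have $\psi=0$, so $a(E_s)=c_s$ and we may compute with polynomials. It suffices to realize each condition separately, in a way stable under small changes, by pairs $(W_k,W_l)$ arbitrarily close to that of $E_s$.

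At a common simple zero $t_0$, the element $w\in W_l$ of order $l$ does not lie in $W_k$. Extend a basis of $W_k$ to a basis of $W_l$ containing $w$, and replace $w$ by $w+\varepsilon(t-t_0)^{l-1}$. This keeps $W_k$ and moves the zero of $m_l$ in either direction.

At a cluster point $t_0$ we put $t=t_0+\varepsilon\sigma$. We show that the rescaled $(m^+,m^-)$ can be made to converge to $(P,P^{(d)})$, up to constant factors, for any polynomial $P$ of degree $e$.

- Near $u_i$, take a basis $h_j=(t-t_0)^j/j!+\cdots$, $1\le j\le l$, whose first $k$ elements span $W_k$. Replace $h_j$ by $h_j+\varepsilon^jy_j$. The rescaled limits are $\sigma^j/j!+y_j$. The Wronskians $P_j$ of the first $j$ of them satisfy $P_j'=P_{j-1}$ and $P_j(0)=\pm y_j$. So $P_l$ is arbitrary up to a factor, and $P_k=P_l^{(d)}$.
- Near $v_j$, add $\sum_{i<l}y_i\varepsilon^{l-i}(t-t_0)^i$ to the basis element of $W_k$ of order $l$. Its rescaled limit is an arbitrary polynomial $H$ of degree $l$, up to a factor. The two Wronskians converge to multiples of $H^{(k-1)}$ and $H^{(l-1)}$.

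By Hurwitz's theorem, the zeros of $P$ and $P^{(d)}$ account for all complex zeros near $t_0$.

Take $P=\prod_{i=0}^{e-1}(\sigma+A^i)$ with $A$ large. The zeros of $P^{(d)}$ are asymptotic to $-A^i(i+1-d)/(i+1)$ for $d\le i\le e-1$, which gives condition 1. The polynomial $P(-\sigma)$ gives condition 2, and $\sigma^e+1$ gives condition 3. Thus $E_s\in S$.

*Claim 2. The function $a$ takes none of the values $b_s$ on $S$.*

Let $E\in S$. Near each $a_i$, the zeros of $m_k$ and $m_l$ coincide.

In a cluster, conditions 1 and 2 give in the limit zeros $p_1\le\dots\le p_e$ and $q_1\le\dots\le q_{e-d}$, listed with multiplicity, such that
$$q_j=p_{j+1}=\dots=p_{j+d-1}\quad\text{for all }j.$$
Suppose the $p_j$ are not all equal, and let $\mu<e$ be the multiplicity of $p_1$. If $\mu\ge2$, then $p_1=p_2=q_1=p_d$, so $\mu\ge d$. But $q_j=p_1$ for all $j\le\min(\mu-1,e-d)$, and this minimum exceeds $\mu-d$. This contradicts $(*)$. Hence $p_1$ is simple, and by symmetry so is $p_e$. Two simple zeros persist under small changes, which contradicts condition 3.

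So in each cluster $m^+$ has a single zero of order $e$. By semicontinuity, the orders there are those of the table. Hence $E$ is a model flag for some nearby values of $u_i,v_j$. Let $(f,g)$ be its pair of polynomials.

Suppose $a(E)=b_s$. Let $\tilde f_1$ be the monic polynomial whose roots are the common zeros near $a_2,\dots,a_r$. By the first part of 1.6, $f$ is proportional to $(t-b_s)\tilde f_1$. The polynomial $g$ is divisible by $\tilde f_1$ and satisfies $\langle f,g\rangle=0$. By skew-symmetry and the open condition (6), $g$ is proportional to $f$.

So the unperturbed $m_l$ has a simple zero at $b_s$. Since $O$ is small, $\alpha$ is nonzero on the corresponding element $w$. By 1.6 we get $m_l(b_s)\ne0$. But $b_s$ is a common zero of $m_k$ and $m_l$, a contradiction.

*Conclusion.* The function $a$ is continuous, so the two claims show that $S$ has infinitely many components, for every sufficiently small $O$.

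Suppose $h$ is a homeomorphism from $(\mathfrak G,\mathfrak{GD}_\gamma)$ to $(\mathfrak G,\mathfrak{GD}_\rho)$. Choose $O$ so that $h(O)$ is semialgebraic. Since $\mathfrak{GD}_\rho$ is semialgebraic, so is every union of components of $h(O)\setminus\mathfrak{GD}_\rho$. Hence $h(S)$ is semialgebraic and has finitely many components. This contradiction proves c).

**d)** For $n\ge3$, apply c) with $k=1$ and $l=3$. For $n=1$ the discriminant is empty.

For $n=2$ the discriminant is the union of two smooth tori: the flags whose point lies on $\gamma$, and the flags whose line is tangent to $\gamma$. By convexity they meet only along the curve of osculating flags.

Near a point of this curve, write $\gamma$ as a graph $y=\varphi(x)$ with $\varphi''>0$, and describe a flag by its point $(x,y)$ and the slope $q$ of its line. Let $\varphi^*$ be the Legendre transform of $\varphi$. Then $\varphi(x)+\varphi^*(q)-qx=\zeta^2$, where $\zeta$ is $q-\varphi'(x)$ times a positive smooth function. In the coordinates $x$, $\eta=y-\varphi(x)$, $\zeta$, the tori are $\{\eta=0\}$ and $\{\eta+\zeta^2=0\}$.

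Along a path $\gamma_\tau$ of convex curves these coordinates depend smoothly on $\tau$. So $\partial_\tau$ has smooth local lifts tangent to both families of tori. Such lifts also exist away from the intersection of the tori. Gluing them and integrating gives the required equivalence. ∎
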